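\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{SectionTheorem}{Theorem}
\newtheorem{SectionCorollary}{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\g{\mathfrak{g}}
\def\k{\mathfrak{k}}
\def\p{\mathfrak{p}}
\def\cH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\bom{\boldsymbol{\omega}}
\def\bTh{\boldsymbol{\Theta}}
\def\bP{\mathbf{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}

\title[Howe duality over the real numbers]{Howe Duality over the Real Numbers: Full computation by reduction to equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

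\begin{document}
\maketitle

\begin{abstract}
We determine the theta correspondence for all real reductive dual pairs of type I and all irreducible admissible representations. The lift of a representation to a larger group equals the lift of the composition factor of least degree in one induced representation, taken in a pair of almost equal rank, where explicit formulas are known. In particular, one lift vanishes exactly when the other does. As an application, all theta lifts and all first occurrences can be computed from Langlands parameters by the Kazhdan--Lusztig--Vogan algorithm. We obtain this by showing that two representations correspond if and only if their infinitesimal characters match and they determine the same simple module over a graded Hecke algebra. The proof interpolates the oscillator representation in the rank of a maximal compact subgroup.
\end{abstract}

\tableofcontents

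\section{Introduction}

The aim of this paper is to compute the theta correspondence for the real reductive dual pairs of type I, with no restriction on the representations or on the sizes of the two groups.

R. Howe \cite{Howe} proved that the oscillator representation defines a bijection between certain irreducible representations of the two members of a real dual pair. The basic problem is then to say which representations occur, and what they correspond to.

Over finite fields, the analogous problem was solved by S.-Y. Pan \cite{Pan}, following a conjecture of A.-M. Aubert, J. Michel and R. Rouquier \cite{AMR} (see also \cite{MQZ}). S. Gurevich and R. Howe \cite{GH} singled out a ``top part'' of that correspondence by means of a notion of rank. S. Kriz \cite{Kriz} gave a full decomposition organized around this top part, passing from the stable range to all other ranges by interpolation of tensor categories. Over $p$-adic fields, the problem was solved by H. Atobe and W. T. Gan \cite{AG} for tempered representations, and by P. Baki\'c and M. Hanzer \cite{BH} in general. The complex pairs and the archimedean pairs of type II are also understood \cite{AB1, Moeglin, LPTZ}.

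For the remaining pairs
\[
(O(p,q),Sp_{2n}(\R)),\qquad (Sp(p,q),O^*(2n)),\qquad (U(p,q),U(p',q')),
\]
the answers known to us are partial. When the two groups have almost equal rank, complete formulas in terms of Langlands parameters are due to C. M\oe glin \cite{Moeglin}, J. Adams and D. Barbasch \cite{AB2}, A. Paul \cite{Paul1,Paul2,Paul3}, and J.-S. Li, A. Paul, E.-C. Tan and C.-B. Zhu \cite{LPTZ}, whose paper covers all quaternionic pairs with $p+q\leq n$. Otherwise, the results concern special situations. These include a compact member \cite{KV}, sufficiently regular discrete series \cite{Li}, representations with a scalar $K$-type \cite{Zhu}, and tempered representations of unitary groups \cite{Atobe, Ichino}.

\vspace{2mm}

We now fix enough notation to state our results; details are in Section \ref{Background}. Let $(G,G')$ be one of the pairs above, in either order, and let $\omega$ be its oscillator representation. For irreducible $\pi$ and $\sigma$, we write $\pi\leftrightarrow\sigma$, or $\theta_{G,G'}(\pi)=\sigma$, if $\pi\boxtimes\sigma$ is a quotient of $\omega$. We put $\theta_{G,G'}(\pi)=0$ if there is no such $\sigma$. An integer $k$ measures by how much $G'$ is larger than $G$, and ``almost equal rank'' means $|k|\leq1$. The \emph{degree} of a representation is the least $d$ such that one of its $K$-types, after removal of the vacuum character, occurs in the $d$th tensor power of the natural representation of $K$.

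Let $G_r$ be the group obtained from $G$ by adding $r$ hyperbolic planes. It has a parabolic subgroup $Q$ with Levi factor $GL_r(D)\times G$, where $D=\R$, $\mathbb H$ or $\C$. Put $m=2$ if $D=\mathbb H$, and $m=1$ otherwise. Let $\chi_s$ be the character of exponent $s$ of (the cover of) $GL_r(D)$ that agrees with the vacuum character on a maximal compact subgroup.

\begin{SectionTheorem}\label{MainThm}
Let $\pi$ be any irreducible representation of $G$, let $r\geq0$, and put $s=(k-mr)/2$. Then $\Ind_Q^{G_r}(\chi_s\boxtimes\pi)$ has exactly one composition factor $\pi^+$ of least degree, counted with multiplicity, and
\begin{equation}\label{MainFormula}
\theta_{G,G'}(\pi)=\theta_{G_r,G'}(\pi^+).
\end{equation}
In particular, one side is zero if and only if the other is. If $k\geq0$, then $r$ can be chosen so that $(G_r,G')$ has almost equal rank.
\end{SectionTheorem}

\begin{SectionCorollary}\label{MainCor}
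For every real dual pair of type I there is a finite algorithm which, given the Langlands parameter of $\pi$, decides whether $\theta_{G,G'}(\pi)\neq0$ and returns its Langlands parameter. The same holds for the first occurrence of $\pi$ in any Witt tower.
\end{SectionCorollary}

\noindent{\bf Remark:} When the left side of \eqref{MainFormula} is non-zero, the formula is close to Kudla's induction principle, in the form refined by $K$-types in \cite{AB1,Paul1,Paul3}. That principle gives no information in the other direction, since $\pi^+$ is a priori only a subquotient of the induced representation. The new assertion is that an occurrence of $\pi^+$ forces an occurrence of $\pi$.

\vspace{2mm}

Theorem \ref{MainThm} comes from an intrinsic description of the correspondence. To an irreducible $\pi$ of degree $d$ we attach a finite-dimensional simple module $M(\pi)$ over a graded Hecke algebra $\cH_d$. It is built from the $K$-types of degree $d$, and we call it the \emph{leading module}. The algebra $\cH_d$ is the same for $G$ and $G'$, and it depends only on their Witt towers.

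\begin{SectionTheorem}\label{CriterionIntro}
We have $\pi\leftrightarrow\sigma$ if and only if the infinitesimal characters of $\pi$ and $\sigma$ match, their degrees are equal, and $M(\pi)\cong M(\sigma)$.
\end{SectionTheorem}

\noindent We restate this in Theorem \ref{Criterion}, together with an equivalent numerical condition.

The use of $K$-types of least degree, and of the operators acting on them, goes back to Howe's proof \cite{Howe}. The case of degree zero is closely related to the work of Zhu \cite{Zhu} and J.-J. Ma \cite{Ma}. Actions of Hecke algebras on invariants in tensor products were constructed in \cite{AS,EFM,CT,Calvert}. From \cite{Kriz} we take the idea of working with an interpolated oscillator representation, although we use none of the results of that paper. We interpolate the maximal compact subgroup of $G'$ in the sense of P. Deligne \cite{Deligne} (compare \cite{Etingof}). The multiplicity spaces of the oscillator representation then become \emph{projective} $G$-modules. Hence every $\pi$ has a non-zero interpolated lift, and the question becomes whether a given $\sigma$ is a quotient of it.

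\vspace{2mm}

\noindent{\bf Remark:} Our results concern the irreducible lift $\theta(\pi)$; we do not decompose the full lift $\Theta(\pi)$. Also, the factor $\pi^+$ is found by the Kazhdan--Lusztig--Vogan algorithm. We do not give a closed combinatorial rule for it of the kind available over $p$-adic fields \cite{BH}.

\vspace{2mm}

The paper is organized as follows. Section \ref{Background} recalls the Fock model and the necessary invariant theory. In Section \ref{Statements}, we construct the leading module and state the criterion precisely. Section \ref{Interpolation} proves the criterion by interpolation. In Section \ref{Reduction}, we deduce Theorem \ref{MainThm} and Corollary \ref{MainCor}. Appendix \ref{Dictionary} is a dictionary with the literature on almost equal rank.

\section{Background}\label{Background}

Here we set up notation which treats the three families at once. Objects attached to $G'$ carry a prime, and all statements are symmetric in $G$ and $G'$.

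\subsection{The Fock model}\label{FockSub}

Let $\g=\k\oplus\p$ be the complexified Cartan decomposition, and let $K$ be the complexification of a maximal compact subgroup of $G$. The following table lists representations $V_c$ of $K$, indexed by \emph{colours} $c=1,2$ or $c=1,2,3,4$.
\[
\begin{array}{c|c|c|l}
D&\text{group}&K&V_1,V_2,\dots\\ \hline
\R&O(p,q)&O_p\times O_q&\C^p,\ \C^q\\
&Sp_{2n}(\R)&GL_n&\C^n,\ (\C^n)^*\\ \hline
\mathbb H&Sp(p,q)&Sp_{2p}\times Sp_{2q}&\C^{2p},\ \C^{2q}\\
&O^*(2n)&GL_n&\C^n,\ (\C^n)^*\\ \hline
\C&U(p,q)&GL_p\times GL_q&\C^p,\ \C^q,\ (\C^p)^*,\ (\C^q)^*\\
&U(p',q')&GL_{p'}\times GL_{q'}&\C^{p'},\ \C^{q'},\ (\C^{q'})^*,\ (\C^{p'})^*
\end{array}
\]
Let $c\mapsto\bar c$ interchange $1$ with $2$ and $3$ with $4$. We call an orbit $\beta=\{c,\bar c\}$ a \emph{type}. The space $V_\beta=V_c\oplus V_{\bar c}$ is the standard representation of $\g$ or its dual, and $\p$ interchanges $V_c$ and $V_{\bar c}$. The sum $V=\bigoplus_cV_c$ is self-dual. Put $N=\dim V_\beta$, and put $\epsilon=1,-1,0$ according as $\g$ is orthogonal, symplectic or general linear. We define
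\[
k=N'-N+\epsilon .
\]
This changes sign when $G$ and $G'$ are interchanged.

The Fock model \cite{Howe} is the symmetric algebra
\[
\omega=S(Z),\qquad Z=\bigoplus_cV_c\otimes V'_c .
\]
The cover of $K$ acts on it by the natural action, multiplied by the \emph{vacuum character} $\mu$. We have $d\mu=\frac12\sum_c\dim(V'_c)\tr_{V_c}$. We always remove this character. Thus a \emph{$G$-module} is a $\g$-module with a compatible algebraic action of $K$, such that $\k$ acts by the differential of that action plus $d\mu$. Tensoring with $\mu$ identifies $G$-modules with genuine Harish-Chandra modules for the metaplectic cover. The category of $G$-modules depends only on $G$ and the Witt tower of $G'$. We work with these algebraic modules throughout; the smooth theory gives the same correspondence \cite{BS}.

We use the following standard properties of $\omega$.
\begin{enumerate}
\item[(F1)] An element of $\p$ acts as multiplication by a $K'$-invariant quadratic, plus an operator lowering the polynomial degree by $2$. The resulting map $\p\to S^2(Z)^{K'}$ is onto, and it is bijective when the factors of $K'$ are large.
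\item[(F2)] The space $\bigoplus_\beta V_\beta\otimes V'_\beta=Z\oplus Z^*$ acts on $\omega$ by multiplications and derivations. This action is $G\times G'$-equivariant, so it defines a homomorphism $\mathbf a:\omega\to\omega\otimes V^*\otimes V'^*$.
\end{enumerate}

Consider partial matchings of $\{1,\dots,h\}$ in which each matched pair $i<j$ is given a colour $c$. Given such a matching, with $f$ unmatched points, we contract the $V'_c$-component of the $i$th factor of $V'^{\otimes h}$ with the dual component of the $j$th factor. We combine the remaining factors with $V^{\otimes f}$ through the projection $V\otimes V'\to Z$, and we multiply by the invariants in (F1). Summing over all coloured partial matchings gives a map
\begin{equation}\label{FFT}
\bigoplus S(\p)\otimes V^{\otimes f}\longrightarrow\Hom_{K'}(V'^{\otimes h},S(Z)).
\end{equation}
By the first fundamental theorem of invariant theory, \eqref{FFT} is onto. By the second, it is bijective in any fixed degree when the factors of $K'$ are large.

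\subsection{Infinitesimal characters}

An infinitesimal character $(\lambda_i)$ determines a multiset $\Lambda$. It consists of the $\lambda_i$ if $\epsilon=0$, and of the $\pm\lambda_i$ otherwise. Let $z_j\in U(\g)^{G_\C}$ be the element acting by $\sum_{x\in\Lambda}x^j$, and let $C$ be the element acting by $\sum\lambda_i^2$. With $B_j$ denoting the Bernoulli polynomials, put
\[
b_j(k)=\frac{B_{j+1}(\frac{1+k}2)-B_{j+1}(\frac{1-k}2)}{j+1}.
\]
For $k\geq0$, this is the $j$th power sum of $\frac{k-1}2,\frac{k-3}2,\dots,\frac{1-k}2$. T. Przebinda's correspondence of infinitesimal characters \cite{Prz} states that
\begin{equation}\label{Prz}
z'_j=z_j+b_j(k)\quad\text{as operators on }\omega,\qquad j\geq1.
\end{equation}
In particular, $C-C'$ is a scalar on $\omega$. We say that the infinitesimal characters of $\pi$ and $\sigma$ \emph{match} if the scalars by which $z_j$ and $z'_j$ act on them satisfy \eqref{Prz}.

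The \emph{Gelfand invariants} are the central elements of $U(\g)$ given by the traces of powers of the matrix of generators in $V_\beta$. By the Perelomov--Popov formulas \cite[Chapter 7]{Molev}, each of them is a polynomial in $N$ and the $z_j$. For $\epsilon$ and the parity of $N$ fixed, this polynomial does not depend on $N$.

\subsection{Degree}

For a $G$-module $X$, put
\[
\Gamma_d(X)=\Hom_K(V^{\otimes d},X)=(X\otimes V^{*\otimes d})^K .
\]
This functor is exact. It is represented by the projective module $P_d$ obtained by inducing $V^{\otimes d}$ from $\k$ to $\g$, which is $S(\p)\otimes V^{\otimes d}$ as a representation of $K$. Every irreducible representation of $K$ occurs in some $V^{\otimes d}$. The \emph{degree} $\deg X$ is the least $d$ with $\Gamma_d(X)\neq0$ (and $\deg 0=\infty$). Note that
\begin{equation}\label{DegDrop}
\deg(X\otimes V^*)\geq\deg X-1 .
\end{equation}

\section{The general statements}\label{Statements}

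In Subsection \ref{LeadingSub}, we define the Hecke algebra and the leading module. In Subsection \ref{CharSub}, we show that the leading module is determined by multiplicities of $K$-types. The criterion is stated in Subsection \ref{MainSub}.

\subsection{The leading module}\label{LeadingSub}

Three kinds of operators act on $\Gamma_d(X)$, naturally in $X$. Let $w_i$ interchange the $i$th and $(i+1)$st factors $V^*$. Let $e_c^i$ project the $i$th factor onto $V_c^*$, and put $e^i_\beta=e^i_c+e^i_{\bar c}$. Let $C_{(i)}$ be the action of $C$ on the tensor product of $X$ with the first $i$ factors, and put
\[
y_i=\tfrac12(C_{(i)}-C_{(i-1)}),\qquad 1\leq i\leq d.
\]
If $\Omega\in\g\otimes\g$ is the Casimir tensor and $X$ is counted as the factor $0$, then
\begin{equation}\label{JM}
y_i=\sum_{0\leq j<i}\Omega_{ji}+\tfrac12(N-\epsilon).
\end{equation}

Put $\delta_c=\dim V_c-\dim V_{\bar c}$, put $\eta=1,-1,0$ for $D=\R,\mathbb H,\C$ respectively, and set
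\[
\kappa_c=\tfrac12(\eta-\delta_c-\delta'_c).
\]
These constants are symmetric in $G,G'$ and depend only on the two Witt towers. Let $R$ be the commutative semisimple algebra with primitive idempotents $e_c$, and let $R_d=R^{\otimes d}\rtimes S_d$. This algebra is generated by the $w_i$ and the $e^i_c$.

\begin{definition}
The algebra $\cH_d$ is generated by $R_d$ and commuting elements $y_1,\dots,y_d$, subject to the following relations.
\begin{enumerate}
\item $y_i$ commutes with $w_j$ for $j\neq i-1,i$, with $e_c^j$ for $j>i$, and with every $e_\beta^j$.
\item $y_{i+1}=w_iy_iw_i+w_i\sum_\beta e^i_\beta e^{i+1}_\beta$.
\item $e^d_c\,y_d\,e^d_c=\kappa_ce^d_c$ for every colour $c$.
\end{enumerate}
\end{definition}

\noindent When there are two colours, this is a presentation of a graded Hecke algebra of type $B$, as in \cite{EFM}. We will only use the relations above.

\begin{lemma}\label{Action}
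If $\deg X\geq d$, the operators $w_i,e^i_c,y_i$ make $\Gamma_d(X)$ an $\cH_d$-module.
\end{lemma}

\begin{proof}
The $y_i$ commute, and (1) is clear. By \eqref{JM}, $y_{i+1}-w_iy_iw_i=\Omega_{i,i+1}$. On $V^*\otimes V^*$, the operator $\Omega$ is the interchange of factors of equal type, minus an operator which factors through trivial representations of $G$. The last term vanishes on $\Gamma_d(X)$ because $\Gamma_{d-2}(X)=0$. This gives (2).

For (3), write $\Omega=\Omega^\k+\Omega^\p$. The part $\Omega^\p$ changes the colour of the last factor, so it does not contribute. On $K$-invariant vectors, the total action of $\k$ is $d\mu$. Hence the part of $y_d$ preserving the colour $c$ is the scalar
\[
\tfrac12(N-\epsilon)-\gamma_c+\langle d\mu,\xi\rangle,
\]
where $\gamma_c$ is the Casimir eigenvalue of $\k$ on $V_c$ and $\xi$ is any weight of $V_c^*$. For a factor $O$, $Sp$ or $GL$ of $K$, we have $\gamma_c=\dim V_c-1$, $\dim V_c+1$ or $\dim V_c$ respectively. In every case $\langle d\mu,\xi\rangle=-\delta'_c/2$. Substituting gives $\kappa_c$.
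\end{proof}

\begin{lemma}\label{Span}
Modulo the endomorphisms which factor through sums of modules $P_f$ with $f<d$, the algebra $\End(P_d)$ is generated by the $w_i$, the $e^i_c$, the $y_i$ and the Gelfand invariants.
\end{lemma}

\begin{proof}
Filter $\End(P_d)=\Hom_K(V^{\otimes d},S(\p)\otimes V^{\otimes d})$ by the degree in $\p$. The symbol of an endomorphism is a $K$-equivariant polynomial function of $x\in\p$ with values in $\End(V^{*\otimes d})$, and symbols multiply under composition. The symbol of $y_i$ is the action of $x$ on the $i$th factor.

By the first fundamental theorem, all symbols are linear combinations of functions
\[
\Big(\prod\tr(x^je_c)\Big)\,A_1\circ w\circ A_2 .
\]
Here $A_1,A_2$ are tensor products of operators $x^je_c$, and $w$ is a Brauer diagram for the invariant form on $V$. Since $x$ interchanges colours, $\tr(x^je_c)$ is zero for odd $j$, and it equals $\frac12\tr_{V_\beta}(x^j)$ for even $j>0$. For $j=0$ it is a constant. Thus the scalar factor is the symbol of a polynomial in the Gelfand invariants.

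If $w$ is a permutation, the remaining factor is the symbol of a product of the listed operators. Otherwise $w$ contains a contraction, and the remaining factor is the symbol of an endomorphism factoring through $P_{d-2}$. Induction on the filtration degree completes the proof.
\end{proof}

\begin{definition}
For an irreducible $G$-module $\pi$ of degree $d$, the \emph{leading module} $M(\pi)$ is the $\cH_d$-module $\Gamma_d(\pi)$.
\end{definition}

Since $P_d$ is projective, $\Gamma_d(\pi)$ is simple over $\End(P_d)$. The Gelfand invariants act on it by scalars, and the endomorphisms factoring through smaller $P_f$ act by zero. Lemma \ref{Span} therefore shows that \emph{$M(\pi)$ is a simple $\cH_d$-module}. It is finite-dimensional by admissibility.

\subsection{Characters of the Hecke algebra}\label{CharSub}

The simple $R_h$-modules are indexed by tuples of partitions $\nu=(\nu_c)$ of total size $h$. Let $M$ be a finite-dimensional $\cH_d$-module, and let
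\[
\underline a=((a_1,\beta_1),\dots,(a_j,\beta_j)),\qquad a_i\in\C,\quad 0\leq j\leq d .
\]
Let $M_{\underline a}$ be the subspace on which, for all $i\leq j$, we have $e^i_{\beta_i}=1$ and $y_i-a_i$ is nilpotent. The copy of $R_{d-j}$ on the last $d-j$ positions acts on it. We write $\mult_M(\underline a,\nu)$ for the multiplicity of $\nu$ in $M_{\underline a}$.

\begin{proposition}\label{Chars}
The numbers $\mult_M(\underline a,\nu)$ determine the composition factors of $M$.
\end{proposition}

\begin{proof}
It suffices to show that they determine the trace of every element of $\cH_d$ on $M$. Let $B$ be the graded algebra generated by $R$ and an element $x$ of degree one, with $xe_c=e_{\bar c}x$. Filter $\cH_d$ by the degree in the $y_i$. Relations (1)--(3) show that the associated graded algebra is a quotient of $B^{\otimes d}\rtimes S_d$.

Modulo commutators, $B^{\otimes d}\rtimes S_d$ is spanned by permutations with one element of a spanning set of $B/[B,B]$ inserted in each cycle. Now $x^he_c$ is a commutator for odd $h$, and $x^he_c\equiv x^he_{\bar c}$ for even $h>0$. So we may take the spanning set consisting of the $e_c$ and the $x^he_\beta$. Since $e_\beta$ is central in $B$, it may be inserted at every position of its cycle.

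Conjugate so that the cycles carrying an element $x^he_\beta$ occupy the first $j$ positions, with $j_1$ positions of type $\{1,2\}$ followed by $j_2$ positions of type $\{3,4\}$. Let $e$ be the idempotent imposing these types. By induction on the filtration degree, $\cH_d/[\cH_d,\cH_d]$ is spanned by elements $uv$, where $v\in R_{d-j}$ and $u$ is the product of $e$ with an element of the algebra generated by $y_1,\dots,y_j$ and $S_{j_1}\times S_{j_2}$.

By (1) and (2), the latter algebra acts on $eM$ through $H_{j_1}\otimes H_{j_2}$, where $H_j$ is the degenerate affine Hecke algebra of type $A$. This action commutes with $R_{d-j}$. For each $\nu$, the numbers $\mult_M(\underline a,\nu)$ give the dimensions of the generalized weight spaces in the multiplicity space of $\nu$ in $eM$. The formal characters of simple $H_j$-modules are linearly independent \cite[Theorem 5.3.1]{Kleshchev}. So these dimensions determine the trace of $u$ on each multiplicity space, and hence the trace of $uv$ on $M$.
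\end{proof}

The relations of $\cH_d$ are preserved by the anti-automorphism fixing $w_i,e_c^i,y_i$. Thus $M^*$ is an $\cH_d$-module on which the generators act by transposes. It has the same multiplicities as $M$. By Proposition \ref{Chars},
\begin{equation}\label{SelfDual}
M^*\cong M\quad\text{for simple }M.
\end{equation}

For a $G$-module $X$ of finite length, let $F_{a,\beta}X$ be the generalized $a$-eigenspace of $y_1$ on $X\otimes V_\beta^*$. These are translation functors. Put $F_{\underline a}=F_{a_j,\beta_j}\cdots F_{a_1,\beta_1}$, and let $S_\nu V=\bigotimes_cS_{\nu_c}V_c$ be the product of Schur functors. If $\deg X\geq d$ and $j+|\nu|=d$, Schur--Weyl duality gives
\begin{equation}\label{MultK}
\mult_{\Gamma_d(X)}(\underline a,\nu)=\dim\Hom_K(S_\nu V,F_{\underline a}X).
\end{equation}

\subsection{The main statement}\label{MainSub}

The precise form of Theorem \ref{CriterionIntro} is as follows.

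\begin{theorem}\label{Criterion}
Let $\pi$ and $\sigma$ be irreducible modules for $G$ and $G'$. The following are equivalent.
\begin{enumerate}
\item $\pi\leftrightarrow\sigma$.
\item The infinitesimal characters match, $\pi$ and $\sigma$ have the same degree $d$, and $M(\pi)\cong M(\sigma)$ as $\cH_d$-modules.
\item The infinitesimal characters match, $\pi$ and $\sigma$ have the same degree $d$, and
\[
\dim\Hom_K(S_\nu V,F_{\underline a}\pi)=\dim\Hom_{K'}(S_\nu V',F_{\underline a}\sigma)
\]
for all $\underline a$ of length $j\leq d$ and all $\nu$ of size $d-j$.
\end{enumerate}
\end{theorem}

\noindent Conditions (2) and (3) are equivalent by Proposition \ref{Chars} and \eqref{MultK}. The case $j=0$ of (3) is Howe's matching of $K$-types of least degree.

\section{Interpolation and proof of the criterion}\label{Interpolation}

In Subsection \ref{IntCat}, we interpolate the oscillator representation in the size of $K'$, while $G$ stays fixed. In Subsection \ref{IntLift}, we compute the lowest piece of the interpolated lift of $\pi$. In Subsection \ref{IntProof}, we return to ordinary representations.

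\subsection{The interpolated oscillator representation}\label{IntCat}

Let $\mathbf t$ be the tuple of dimensions of the standard representations of the factors of $K'$. Let $\cD$ be the tensor product of Deligne's categories \cite{Deligne} for these factors, taken at the actual value of $\mathbf t$. We recall its properties.

The category $\cD$ is generated by objects $V'_c$. The spaces of morphisms between their tensor products have bases of diagrams which do not depend on $\mathbf t$. Composition is polynomial in $\mathbf t$, which enters only through closed loops. There is a tensor functor $\Phi:\cD\to\mathrm{Rep}(K')$, and it is full by the first fundamental theorem. On the morphisms between two given tensor products, $\Phi$ is bijective when $\mathbf t$ is large. We allow countable direct sums in $\cD$.

The Lie algebra $\g'$, the modules $P'_h=S(\p')\otimes V'^{\otimes h}$, and the Fock space $S(Z)$ are built from the $V'_c$ by Schur functors. Their structure maps, including the action of $G$ on $S(Z)$ and the map $\mathbf a$, are built from permutations and contractions, with coefficients polynomial in $\mathbf t$. They therefore make sense in $\cD$. We write $\bP_h$ and $\bom$ for the resulting modules, so that $\Phi\bP_h=P'_h$ and $\Phi\bom=\omega$.

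An identity between such maps is, in each degree, a system of polynomial equations in $\mathbf t$. \emph{If it holds for all large $\mathbf t$ of given parities, it holds in $\cD$.} This applies to the module axioms, to the equivariance of $\mathbf a$, and to the fact that $C-C'$ is a scalar. It also applies to the formulas, obtained from \eqref{Prz}, which express the Gelfand invariants of $\g'$ on $\omega$ as polynomials in $N'$ and the $z_j$.

Let $\cA$ be the linear category with objects $\bP_h$, $h\geq0$, and with $\g'$-linear maps as morphisms. Thus
\[
\Hom_\cA(\bP_h,\bP_f)=\Hom_\cD(V'^{\otimes h},S(\p')\otimes V'^{\otimes f}).
\]
An \emph{$\cA$-module} is a contravariant linear functor $Y$ on $\cA$, and we write $Y(h)$ for its value on $\bP_h$. The proof of Lemma \ref{Span} only uses diagrams, so the lemma also holds for $\End_\cA(\bP_d)$.

There are two basic examples. First,
\[
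\bom(h)=\Hom_\cD(V'^{\otimes h},\bom)=\Hom_{\g'}(\bP_h,\bom)
\]
is an $\cA$-module with a commuting action of $G$. Second, an ordinary $G'$-module $\sigma$ gives the $\cA$-module $\Gamma'\sigma$, with values $\Gamma'_h(\sigma)$. If $\sigma$ is irreducible, then $\Gamma'\sigma$ is simple, because the $P'_h$ are projective and $\Phi$ is full. Fullness also gives a surjection $\bom(h)\to\Gamma'_h(\omega)$.

\begin{lemma}\label{Descent}
Let $\pi$ and $\sigma$ be modules for $G$ and $G'$. Then homomorphisms $\omega\to\pi\boxtimes\sigma$ correspond bijectively to $G$-linear maps of $\cA$-modules $\bom(\cdot)\to\pi\otimes\Gamma'\sigma$.
\end{lemma}

\begin{proof}
Each graded piece of $\bom$ is a direct summand of a finite sum of objects $V'^{\otimes h}$ of $\cD$. By the Yoneda lemma, the $K'$-linear maps $\phi:\Phi\bom\to\pi\otimes\sigma$ correspond bijectively to the families of maps $\bom(h)\to\pi\otimes\Gamma'_h(\sigma)$ which are natural with respect to $\cD$. The family attached to $\phi$ is the composite of the surjection $\bom(h)\to\Gamma'_h(\omega)$ with $\Gamma'_h(\phi)$. Hence it is $G$-linear if and only if $\phi$ is.

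If $\phi$ is $\g'$-linear, the family is $\cA$-linear. Conversely, $\g'$ is a direct summand of $V'\otimes V'$, so the action of $\g'$ on maps out of $V'^{\otimes h}$ is given by a morphism $\bP_{h+2}\to\bP_h$. If the family commutes with these morphisms, then $\phi$ is $\g'$-linear.
\end{proof}

\subsection{The interpolated lift}\label{IntLift}

Iterate the map $\mathbf a$ of (F2), placing each new pair of factors next to the oscillator representation. This gives homomorphisms
\[
\mathbf a_h:\bom\to\bom\otimes V^{*\otimes h}\otimes V'^{*\otimes h}.
\]
The image of the vacuum vector is an element $\iota_h=\mathbf a_h(1)\in\Gamma_h(\bom(h))$. Its component of polynomial degree $h$ is the product map $V^{\otimes h}\otimes V'^{\otimes h}\to S^h(Z)$, and its other components have smaller degree. The operators $w_i,e^i_c,y_i$ of $G$ and $w'_i,e'^i_c,y'_i$ of $G'$ all act on $\Gamma_h(\bom(h))$.

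\begin{lemma}\label{Swap}
We have $y_i\iota_h=y'_i\iota_h$. The elements $(w_i-w'_i)\iota_h$ and $(e^i_c-e'^i_c)\iota_h$ have polynomial degree less than $h$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the scalar $C-C'$ on $\bom$. Since $\mathbf a_i$ is a homomorphism, $C_{(i)}-C'_{(i)}$ acts by $\gamma$ on its image. We have $\mathbf a_h=(\mathbf a_i\otimes1)\mathbf a_{h-i}$, and therefore
\[
(C_{(i)}-C'_{(i)})\,\mathbf a_h=\gamma\,\mathbf a_h,\qquad 0\leq i\leq h.
\]
Subtracting consecutive equations gives the first claim. The second holds because the product map is symmetric and pairs equal colours.
\end{proof}

\begin{lemma}\label{Free}
\begin{enumerate}
\item As a $G$-module, $\bom(h)$ is the direct sum of a copy of $P_h$, embedded by $\iota_h$, and finitely many modules $P_f$ with $f<h$.
\item The $\cA$-module $\Gamma_d(\bom(\cdot))$ is generated by its values on the objects $\bP_f$ with $f\leq d$.
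\end{enumerate}
\end{lemma}

\begin{proof}
(1) In each polynomial degree, $\bom(h)$ is the space which appears on the right of \eqref{FFT} for large $\mathbf t$. Hence \eqref{FFT} is an isomorphism onto $\bom(h)$. Each coloured partial matching gives a $K$-linear map $V^{\otimes f}\to\bom(h)$. For the empty matching, we replace this map by $\iota_h$, which has the same top component. Extend these maps to a homomorphism $\bigoplus P_f\to\bom(h)$. By (F1), it is filtered, with associated graded map \eqref{FFT}. So it is an isomorphism.

(2) Interchanging the two groups in this construction gives a homomorphism
\[
\bigoplus\bP_f\longrightarrow\Hom_K(V^{\otimes d},\bom),\qquad f\leq d .
\]
We must show that it is onto after applying $\Hom_\cD(V'^{\otimes h},-)$ for any $h$. It suffices to check this for the associated graded map, which is \eqref{FFT} with the two groups interchanged. That map involves no contraction of the objects $V'_c$. Composition with it therefore creates no closed loops, and its matrix in the diagram bases is independent of $\mathbf t$. For large $\mathbf t$ it is onto, by the first fundamental theorem for $K$ and the reductivity of $K'$. Hence it is onto for every $\mathbf t$.
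\end{proof}

Fix an irreducible $G$-module $\pi$ of degree $d$. Its \emph{interpolated lift} is the $\cA$-module
\[
\bTh(h)=\Hom_G(\bom(h),\pi)^*.
\]
These spaces are finite-dimensional by Lemma \ref{Free}(1). Since $\pi$ is irreducible, the canonical map
\begin{equation}\label{Can}
\bom(\cdot)\longrightarrow\pi\otimes\bTh
\end{equation}
is onto. Every $G$-linear map of $\cA$-modules $\bom(\cdot)\to\pi\otimes Y$ factors uniquely through it.

\begin{proposition}\label{Lift}
\begin{enumerate}
\item $\bTh(h)=0$ for $h<d$.
\item With the operators $w'_i,e'^i_c,y'_i$, the space $\bTh(d)$ is an $\cH_d$-module isomorphic to $M(\pi)$.
\item $\bTh$ is generated by $\bTh(d)$.
\item If the infinitesimal characters of $\pi$ and $\sigma$ match, then each Gelfand invariant of $\g'$ acts on $\bTh$ by the same scalar as on $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Hom_G(P_f,\pi)=0$ for $f<d$. So Lemma \ref{Free}(1) gives (1), and it shows that
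\[
\Hom_G(\bom(d),\pi)\longrightarrow\Gamma_d(\pi),\qquad\phi\longmapsto\phi\circ\iota_d,
\]
is bijective.

Every such $\phi$ kills the elements of polynomial degree less than $d$, since their $K$-types occur in tensor powers $V^{\otimes f}$ with $f<d$. Let $u$ be one of $w_i,e^i_c,y_i$, and let $u'$ be the corresponding operator of $G'$. By Lemma \ref{Swap} and the naturality of $u$,
\[
(\phi\circ u')\circ\iota_d=\phi\circ(u\,\iota_d)=u(\phi\circ\iota_d).
\]
Thus $\bTh(d)=M(\pi)^*$, with $u'$ acting as the transpose of $u$. Now (2) follows from \eqref{SelfDual}.

Applying the exact functor $\Gamma_d$ to \eqref{Can} gives a surjection of $\cA$-modules $\Gamma_d(\bom(\cdot))\to M(\pi)\otimes\bTh$. Since $M(\pi)\neq0$, Lemma \ref{Free}(2) and (1) give (3).

Finally, on $\bom$ each Gelfand invariant of $\g'$ is the polynomial in $N'$ and the $z_j+b_j(k)$ given by the Perelomov--Popov formulas. The $z_j$ act on $\pi$ by scalars, so (4) follows from the surjectivity of \eqref{Can}.
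\end{proof}

\subsection{The proof of Theorem \ref{Criterion}}\label{IntProof}

It remains to prove that (1) and (2) are equivalent. By Lemma \ref{Descent} and the universal property of \eqref{Can},
\begin{equation}\label{Key}
\Hom_{G\times G'}(\omega,\pi\boxtimes\sigma)=\Hom_\cA(\bTh,\Gamma'\sigma).
\end{equation}

Assume (1). The infinitesimal characters match by \eqref{Prz}. By \eqref{Key}, there is a non-zero map $\bTh\to\Gamma'\sigma$, and it is onto because $\Gamma'\sigma$ is simple. Parts (1) and (3) of Proposition \ref{Lift} show that $\deg\sigma=d$. By part (2), $M(\sigma)$ is a non-zero quotient of the simple module $M(\pi)$. This proves (2).

Assume (2), and let $A=\End_\cA(\bP_d)$. We compare the $A$-modules $\bTh(d)$ and $\Gamma'_d(\sigma)$. The endomorphisms factoring through smaller $\bP_f$ act by zero on both. The Gelfand invariants act by the same scalars, by Proposition \ref{Lift}(4). By Proposition \ref{Lift}(2) and our assumption, there is an isomorphism between them commuting with all $w'_i,e'^i_c,y'_i$. Lemma \ref{Span} shows that it is an isomorphism of $A$-modules. Call this simple $A$-module $M$.

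Let $\Delta$ be the $\cA$-module induced from $M$, so that $\Delta(h)=M\otimes_A\Hom_\cA(\bP_h,\bP_d)$. It is generated by $\Delta(d)=M$. Its proper submodules are exactly those vanishing on $\bP_d$, so it has a unique maximal submodule. The simple module $\Gamma'\sigma$ is a quotient of $\Delta$, and is therefore the quotient by that submodule. By Proposition \ref{Lift}(3), $\bTh$ is also a non-zero quotient of $\Delta$. Hence $\bTh$ maps onto $\Gamma'\sigma$, and \eqref{Key} gives $\pi\leftrightarrow\sigma$. \qed

\section{The reduction to equal rank}\label{Reduction}

We show in Subsection \ref{IndSub} that induction from the characters $\chi_s$ does not change the leading module. This gives Theorem \ref{MainThm} in Subsection \ref{ProofSub}. The algorithm is described in Subsection \ref{AlgSub}.

\subsection{An induction rule}\label{IndSub}

In the order of the table in Subsection \ref{FockSub}, the group $G_r$ is $O(p+r,q+r)$, $Sp_{2n+2r}(\R)$, $Sp(p+r,q+r)$, $O^*(2n+4r)$, or the unitary group with both indices increased by $r$. We mark its data with a subscript $r$. We have $N_r=N+2mr$, so the integer attached to $(G_r,G')$ is $k-2mr$. The numbers $\delta_c$ do not change. Therefore the pairs $(G,G')$ and $(G_r,G')$ have the same algebras $\cH_d$, the same category of $G'$-modules, and the same leading modules $M(\sigma)$.

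Let $L$ be the maximal compact subgroup of $GL_r(D)$. The differential of the vacuum character of $G_r$ vanishes on the Lie algebra of $L$. The restriction of that character to the cover of $L$ therefore extends uniquely to a locally constant character $\chi_0$ of the cover of $GL_r(D)$. We put $\chi_s=\chi_0|\cdot|_D^s$, where $|\cdot|_D$ is $|\det|$, the reduced norm, or $|\det|^2$, for $D=\R,\mathbb H,\C$ respectively. For a finite-dimensional representation $E$ of $GL_r(D)$ and a $G$-module $X$ of finite length, write
\[
I(E,X)=\Ind_Q^{G_r}\big((\chi_s\otimes E)\boxtimes X\big),
\]
using normalized induction.

\begin{proposition}\label{IndProp}
Let $\pi$ be an irreducible $G$-module of degree $d$, and let $s\in\C$. All composition factors of $I(1,\pi)$ have degree at least $d$. Exactly one of them, counted with multiplicity, has degree $d$. This factor $\pi^+$ satisfies $M(\pi^+)\cong M(\pi)$.
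\end{proposition}

\begin{proof}
As a representation of $L\times K$, each $V_{r,c}$ is the direct sum of $V_c$, on which $L$ acts trivially, and a space on which $K$ acts trivially. By Frobenius reciprocity,
\[
\Hom_{K_r}(S_\nu V_r,I(E,X))=\Hom_{L\times K}(S_\nu V_r,E\boxtimes X).
\]
As a representation of $K$, the complement of $S_\nu V$ in $S_\nu V_r$ is a sum of constituents of tensor powers $V^{\otimes f}$ with $f<|\nu|$. It follows that
\begin{equation}\label{Frob1}
\deg I(E,X)\geq\deg X,
\end{equation}
and that
\begin{equation}\label{Frob2}
\Hom_{K_r}(S_\nu V_r,I(1,X))=\Hom_K(S_\nu V,X)\quad\text{if }|\nu|\leq\deg X .
\end{equation}

The representation $V_{r,\beta}^*$ has a $Q$-stable filtration whose middle quotient is $V_\beta^*$, and whose two other quotients are representations of $GL_r(D)$. We apply the tensor identity for induction. On $I(1,X)$, the element $C$ acts as the corresponding element for $X$, plus a constant independent of $X$. Taking generalized eigenspaces, we obtain in the Grothendieck group
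\[
[F_{a,\beta}I(1,X)]=[I(1,F_{a,\beta}X)]+[Y],
\]
where $Y$ is a sum of subquotients of modules $I(E,X)$. By \eqref{Frob1}, $\deg Y\geq\deg X$. Iterating and using \eqref{DegDrop}, we find for every $\underline a$ of length $j$ that
\[
[F_{\underline a}I(1,\pi)]=[I(1,F_{\underline a}\pi)]+[Y'],\qquad\deg Y'>d-j .
\]
Since $\deg F_{\underline a}\pi\geq d-j$, formula \eqref{Frob2} gives
\[
\dim\Hom_{K_r}(S_\nu V_r,F_{\underline a}I(1,\pi))=\dim\Hom_K(S_\nu V,F_{\underline a}\pi)
\]
whenever $|\nu|=d-j$.

By \eqref{Frob1} and Lemma \ref{Action}, $\Gamma_d(I(1,\pi))$ is an $\cH_d$-module. By \eqref{MultK} and Proposition \ref{Chars}, it has the same composition factors as $M(\pi)$. So it is simple and isomorphic to $M(\pi)$. The claim follows because $\Gamma_d$ is exact and the action of $\cH_d$ is natural.
\end{proof}

\subsection{The proof of Theorem \ref{MainThm}}\label{ProofSub}

Take $s=(k-mr)/2$. The existence and uniqueness of $\pi^+$ are given by Proposition \ref{IndProp}. The multiset $\Lambda$ of $\pi^+$ is obtained from that of $\pi$ by adjoining the $mr$ numbers
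\[
\tfrac{k-1}2,\ \tfrac{k-3}2,\ \dots,\ \tfrac{k+1}2-mr
\]
and their negatives. Hence $z_j$ increases by $b_j(k)-b_j(k-2mr)$. So the infinitesimal character of $\sigma$ matches that of $\pi$ for $(G,G')$ if and only if it matches that of $\pi^+$ for $(G_r,G')$.

The modules $\pi$ and $\pi^+$ have the same degree and the same leading module. Applying Theorem \ref{Criterion} to both pairs, we get
\[
\pi\leftrightarrow\sigma\quad\Longleftrightarrow\quad\pi^+\leftrightarrow\sigma
\]
for every irreducible $\sigma$. This is \eqref{MainFormula}.

Finally, let $k\geq0$. If $m=1$, there is an $r\geq0$ with $|k-2r|\leq1$. If $m=2$, then $k$ is odd, and there is an $r\geq0$ with $|k-4r|=1$. \qed

\subsection{The computation of lifts}\label{AlgSub}

We use two published tools. The first is the explicit correspondence for $|k|\leq1$, recalled in Appendix \ref{Dictionary}. The second is the Kazhdan--Lusztig--Vogan algorithm, which expresses irreducible modules in terms of standard modules and conversely. For linear groups it is due to Lusztig and Vogan \cite{Vogan}. Its extension to disconnected groups such as $O(p,q)$ with $p+q$ even is in \cite{LV,ALTV}, and the metaplectic case is in \cite{RT}. Together with Blattner's formula and Frobenius reciprocity, it gives the multiplicity of any $K$-type in any irreducible module. Together with induction in stages and the Hecht--Schmid identities, it gives the composition factors of parabolically induced modules (see \cite{VoganBook, ALTV}).

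\begin{proof}[Proof of Corollary \ref{MainCor}]
Suppose first that $k\geq0$, and choose $r$ with $|k-2mr|\leq1$.
\begin{enumerate}
\item Compute the composition factors of $\Ind_Q^{G_r}(\chi_s\boxtimes\pi)$ for $s=(k-mr)/2$.
\item For $h=0,1,2,\dots$, test whether some composition factor has a $K_r$-type in $V_r^{\otimes h}$. This stops at $h=\deg\pi$, and the factor found is $\pi^+$.
\item Apply the explicit correspondence for $(G_r,G')$ to $\pi^+$.
\end{enumerate}
By Theorem \ref{MainThm}, the result is $\theta_{G,G'}(\pi)$.

If $k<0$, there are only finitely many irreducible $G'$-modules whose infinitesimal character matches that of $\pi$. We compute their lifts to $G$ by the procedure above, and check whether one of them is $\pi$.

To find a first occurrence, we run through the Witt tower in increasing order. The search stops, since every irreducible module occurs in the stable range \cite{PP}.
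\end{proof}

\noindent{\bf Example:} Let $G$ be the trivial group $Sp_0(\R)$, and let $G'$ be $O(2,2)$, $O(4,0)$ or $O(0,4)$. Then $k=3$, and we may take $r=s=1$. The induced module is the principal series of $SL_2(\R)$ whose composition factors are the trivial representation and the discrete series of lowest weights $\pm2$. The factor $\pi^+$ is the one containing the weight $(p-q)/2$. It is the Langlands quotient for $O(2,2)$, and a discrete series submodule for the compact groups. In each case, Theorem \ref{MainThm} says that $\pi^+$ corresponds to the trivial representation of $G'$, as is classically known.

\appendix
\section{Dictionary with the literature on almost equal rank}\label{Dictionary}

The following table gives the integer $k$ for each ordered pair.
\[
\begin{array}{c|c|c}
G&G'&k\\ \hline
Sp_{2n}(\R)&O(p,q)&p+q-2n-1\\
O(p,q)&Sp_{2n}(\R)&2n-p-q+1\\
Sp(p,q)&O^*(2n)&2(n-p-q)-1\\
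O^*(2n)&Sp(p,q)&2(p+q-n)+1\\
U(p,q)&U(p',q')&p'+q'-p-q
\end{array}
\]
Thus $|k|\leq1$ holds in exactly the cases listed below. In each of them, the cited papers determine which representations occur and give the correspondence in terms of Langlands parameters.
\begin{itemize}
\item $(O(p,q),Sp_{2n}(\R))$ with $p+q=2n$ or $2n+2$: \cite{Moeglin,Paul3}.
\item $(O(p,q),Sp_{2n}(\R))$ with $p+q=2n+1$: \cite{AB2}.
\item $(Sp(p,q),O^*(2n))$ with $p+q=n$ or $n-1$: \cite{LPTZ}.
\item $(U(p,q),U(p',q'))$ with $p+q=p'+q'$: \cite{Paul1}.
\item $(U(p,q),U(p',q'))$ with $p+q=p'+q'\pm1$: \cite{Paul2}.
\end{itemize}
These papers normalize the oscillator representation in slightly different ways. Their correspondences differ from ours at most by twists by characters and by passage to contragredients. The dictionary is fixed by comparing the actions of the maximal compact subgroups on the Fock model with those in Subsection \ref{FockSub}.

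\begin{thebibliography}{99}

\bibitem{AB1} J. Adams, D. Barbasch. Reductive dual pair correspondence for complex groups. \emph{J. Funct. Anal.} 132 (1995).

\bibitem{AB2} J. Adams, D. Barbasch. Genuine representations of the metaplectic group. \emph{Compositio Math.} 113 (1998).

\bibitem{ALTV} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan. Unitary representations of real reductive groups. \emph{Ast\'erisque} 417 (2020).

\bibitem{AS} T. Arakawa, T. Suzuki. Duality between $\mathfrak{sl}_n(\C)$ and the degenerate affine Hecke algebra. \emph{J. Algebra} 209 (1998).

\bibitem{Atobe} H. Atobe. On the non-vanishing of theta liftings of tempered representations of $U(p,q)$. \emph{Adv. Math.} 363 (2020).

\bibitem{AG} H. Atobe, W. T. Gan. Local theta correspondence of tempered representations and Langlands parameters. \emph{Invent. Math.} 210 (2017).

\bibitem{AMR} A.-M. Aubert, J. Michel, R. Rouquier. Correspondance de Howe pour les groupes r\'eductifs sur les corps finis. \emph{Duke Math. J.} 83 (1996).

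\bibitem{BH} P. Baki\'c, M. Hanzer. Theta correspondence for $p$-adic dual pairs of type I. \emph{J. Reine Angew. Math.} 774 (2021).

\bibitem{BS} Y. Bao, B. Sun. Coincidence of algebraic and smooth theta correspondences. \emph{Represent. Theory} 21 (2017).

\bibitem{Calvert} K. Calvert. Compact Schur--Weyl duality and the affine type B/C Brauer algebra. Preprint, 2020.

\bibitem{CT} D. Ciubotaru, P. Trapa. Functors for unitary representations of classical real groups and affine Hecke algebras. \emph{Adv. Math.} 227 (2011).

\bibitem{Deligne} P. Deligne. La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel. In \emph{Algebraic groups and homogeneous spaces}, Tata Inst. Fund. Res., 2007.

\bibitem{Etingof} P. Etingof. Representation theory in complex rank, II. \emph{Adv. Math.} 300 (2016).

\bibitem{EFM} P. Etingof, R. Freund, X. Ma. A Lie-theoretic construction of some representations of the degenerate affine and double affine Hecke algebras of type $BC_n$. \emph{Represent. Theory} 13 (2009).

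\bibitem{GH} S. Gurevich, R. Howe. Rank and duality in representation theory. \emph{Jpn. J. Math.} 15 (2020).

\bibitem{Howe} R. Howe. Transcending classical invariant theory. \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{Ichino} A. Ichino. Theta lifting for tempered representations of real unitary groups. \emph{Adv. Math.} 398 (2022).

\bibitem{KV} M. Kashiwara, M. Vergne. On the Segal--Shale--Weil representations and harmonic polynomials. \emph{Invent. Math.} 44 (1978).

\bibitem{Kleshchev} A. Kleshchev. \emph{Linear and projective representations of symmetric groups}. Cambridge Univ. Press, 2005.

\bibitem{Kriz} S. Kriz. Howe duality over finite fields III: Full computation and the Gurevich--Howe conjectures. Preprint, 2025.

\bibitem{Li} J.-S. Li. Theta lifting for unitary representations with nonzero cohomology. \emph{Duke Math. J.} 61 (1990).

\bibitem{LPTZ} J.-S. Li, A. Paul, E.-C. Tan, C.-B. Zhu. The explicit duality correspondence of $(Sp(p,q),O^*(2n))$. \emph{J. Funct. Anal.} 200 (2003).

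\bibitem{LV} G. Lusztig, D. Vogan. Quasisplit Hecke algebras and symmetric spaces. \emph{Duke Math. J.} 163 (2014).

\bibitem{Ma} J.-J. Ma. Derived functor modules, dual pairs and $U(\g)^K$-actions. \emph{J. Algebra} 450 (2016).

\bibitem{MQZ} J.-J. Ma, C. Qiu, J. Zou. Generic Hecke algebra and theta correspondence over finite fields. arXiv:2208.00431.

\bibitem{Moeglin} C. M\oe glin. Correspondance de Howe pour les paires r\'eductives duales: quelques calculs dans le cas archim\'edien. \emph{J. Funct. Anal.} 85 (1989).

\bibitem{Molev} A. Molev. \emph{Yangians and classical Lie algebras}. Amer. Math. Soc., 2007.

\bibitem{Pan} S.-Y. Pan. Howe correspondence of unipotent characters for a finite symplectic/even-orthogonal dual pair, arXiv:1901.00623; Lusztig correspondence and Howe correspondence for finite reductive dual pairs, arXiv:1906.01158.

\bibitem{Paul1} A. Paul. Howe correspondence for real unitary groups. \emph{J. Funct. Anal.} 159 (1998).

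\bibitem{Paul2} A. Paul. Howe correspondence for real unitary groups II. \emph{Proc. Amer. Math. Soc.} 128 (2000).

\bibitem{Paul3} A. Paul. On the Howe correspondence for symplectic-orthogonal groups. \emph{J. Funct. Anal.} 228 (2005).

\bibitem{PP} V. Protsak, T. Przebinda. On the occurrence of admissible representations in the real Howe correspondence in stable range. \emph{Manuscripta Math.} 126 (2008).

\bibitem{Prz} T. Przebinda. The duality correspondence of infinitesimal characters. \emph{Colloq. Math.} 70 (1996).

\bibitem{RT} D. Renard, P. Trapa. Irreducible genuine characters of the metaplectic group: Kazhdan--Lusztig algorithm and Vogan duality. \emph{Represent. Theory} 4 (2000).

\bibitem{VoganBook} D. Vogan. \emph{Representations of real reductive Lie groups}. Birkh\"auser, 1981.

\bibitem{Vogan} D. Vogan. Irreducible characters of semisimple Lie groups III. \emph{Invent. Math.} 71 (1983); G. Lusztig, D. Vogan. Singularities of closures of $K$-orbits on flag manifolds. \emph{Ibid.}

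\bibitem{Zhu} C.-B. Zhu. Representations with scalar $K$-types and applications. \emph{Israel J. Math.} 135 (2003).

\end{thebibliography}

\end{document}
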